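# Solidity and ergodicity of nonsingular Bernoulli actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonsingular Bernoulli action of a countable group is solid, with no assumption on the group, the base space or the marginals. This settles the problem raised by Hasegawa–Isono–Kanda and by Vaes–Verjans. The method also applies to nonsingular Gaussian actions. We then prove, for every countable group, that a Bernoulli action with pointwise bounded marginals is either dissipative or weakly mixing, and we show that this fails for general marginals. For acylindrically hyperbolic groups we obtain a sharper alternative: such an action is either dissipative, or nonamenable and strongly ergodic.

## 1. Introduction

Let a countable group $G$ act on a countable set $I$, and let $(\mu_i)_{i\in I}$ be probability measures on a standard Borel space $A$. The associated *Bernoulli action* is
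$$G\curvearrowright (X,\mu)=\prod_{i\in I}(A,\mu_i),\qquad (gx)_{gi}=x_i .$$
Write $\mathsf H(\alpha,\beta)^2=\int(\sqrt{d\alpha}-\sqrt{d\beta})^2$. By Kakutani's theorem [Ka], the action is nonsingular if and only if, for every $g\in G$,
$$\mu_{gi}\sim\mu_i\ \text{ for all } i,\qquad \sum_{i}\mathsf H(\mu_i,\mu_{gi})^2<\infty. \tag{1}$$
The main case is $I=G$. There the action is essentially free whenever $\mu$ is atomless [BV1, §2.2].

### Solidity

A nonsingular action on an atomless space, with orbit relation $R$, is *solid* if the following holds. For every subequivalence relation $S\subset R$ there is a countable partition into $S$-invariant sets $X_0,X_1,\dots$ such that $S|_{X_0}$ is hyperfinite and $S|_{X_n}$ is strongly ergodic for $n\ge1$.

Measure preserving Bernoulli actions are solid, by Ozawa [Oz] for exact groups and by Chifan–Ioana [CI] in general. Boutonnet [Bo] treated measure preserving Gaussian actions. Two families of Bernoulli actions without invariant measure were known to be solid.

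* Hasegawa–Isono–Kanda [HIK] proved solidity when $G$ is exact, $A=\{0,1\}$, and each $g$ satisfies $\mu_{gi}=\mu_i$ for all but finitely many $i$.
* Vaes–Verjans [VV] proved it for a family of actions of free products $\mathbb Z*\Lambda$ with two distinct marginals.

The introduction of [VV] states two open problems: whether all nonsingular Bernoulli actions are solid, and whether their crossed products are solid when $G$ is bi-exact. We solve both. Call a representation *tempered* if it is weakly contained in the regular representation.

**Theorem A.** *The following actions of a countable group $G$ are solid.*

1. *Every nonsingular Bernoulli action such that $\mu$ is atomless and $G\curvearrowright I$ has amenable stabilizers.*
2. *The nonsingular Gaussian action [AIM] of every affine isometric action on a separable infinite-dimensional real Hilbert space whose linear part has a tempered tensor power.*

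**Corollary B.** *If $G$ is bi-exact and an action as in Theorem A is essentially free, then $L^\infty(X)\rtimes G$ is solid: every diffuse subalgebra with expectation has amenable relative commutant.*

For example, let $G$ be a nonelementary discrete automorphism group of a locally finite tree, with Poincaré exponent $\delta$. Its Gaussian actions $\widehat\alpha^t$ are dissipative for $t>2\sqrt{2\delta}$ and strongly ergodic for small $t$ [AIM]. They are ergodic and nonamenable for all $t<2\sqrt{2\delta}$ [MV, §6]. Theorem A shows that they are strongly ergodic in this whole range.

### Ergodicity

Put $w_x(g)=\frac{d(g^{-1}_*\mu)}{d\mu}(x)$. The action is *conservative* if $\sum_g w_x(g)=\infty$ a.e., and *dissipative* if this sum is finite a.e. A basic problem is whether conservative Bernoulli actions are ergodic. The usual hypothesis, in the form used in [BV1], is
$$\sup_{g\in G}\Big|\log\frac{d\mu_{gi}}{d\mu_i}(a)\Big|<\infty\quad\text{for every $i$ and $\mu_i$-a.e. } a. \tag{D}$$
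For $I=G$ and a nontrivial two-point base, this says that $\mu_g(0)$ stays away from $0$ and $1$.

In that two-point setting, conservativity was shown to imply ergodicity by Kosloff [Ko] for $\mathbb Z$ and some other amenable groups, and by Danilenko [Da] for all amenable groups. For abelian groups, results without (D) appear in [BKV, BV2].

For nonamenable groups, the general results need more than conservativity. Björklund–Kosloff–Vaes [BKV] assume "strong conservativeness", and Berendschot–Vaes [BV1, Theorem C] assume a growth condition. Berendschot [Be] obtains the alternative between dissipativity and weak mixing along one-parameter families, except at the critical parameter. He obtains strong ergodicity for small parameters.

**Theorem C.** *Let $G$ be any countable group, acting on $I$ with finite stabilizers. A nonsingular Bernoulli action satisfying (D) is either dissipative or conservative. If it is conservative, it has the following property.*

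> **(W)** *For all sets $U_1,\dots,U_k$ of positive measure there is $g\in G$ with $\mu(gU_j\cap U_l)>0$ for all $j,l$.*

*In particular it is ergodic and weakly mixing.*

Section 6 gives a conservative, nonergodic Bernoulli action with a four-point base. Thus (D) cannot simply be dropped.

Call an action on a connected countable Gromov hyperbolic graph *nonelementary* if it has unbounded orbits and no finite orbit in the boundary. The graph need not be locally finite, and the action need not be proper. Every acylindrically hyperbolic group has such an action [Os].

**Theorem D.** *In Theorem C, assume that $G$ has a nonelementary action on a hyperbolic graph and that the Bernoulli action is essentially free. Then the Bernoulli action is either dissipative, or nonamenable and strongly ergodic.*

Thus, for a nonelementary hyperbolic group and $I=G$, every atomless nondissipative Bernoulli action satisfying (D) gives a nonamenable solid factor. We do not know whether Theorem D holds for all nonamenable groups.

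### Method

For Theorem A we apply a small amount of noise to a point $x$. We then measure the influence of each coordinate on a rapidly oscillating invariant function. These influences form a Reiter sequence. The key estimate, Lemma 2.5, says that suitably normalized influences depend in a Lipschitz way on the product measure, for exactly the distance that appears in (1).

This argument draws on Popa's spectral gap method [Po] as used in [CI], on Peterson's normalized derivations [Pe], and on noise sensitivity [BKS].

Theorem C is a Hopf argument, as in [Ko, Da, BKV]. The new ingredient is an averaging kernel, Lemma 4.1, which needs only conservativity.

## 2. Five lemmas

Statements about equivalence relations are modulo null sets. Subrelations, restrictions and increasing unions of hyperfinite relations are hyperfinite. By Connes–Feldman–Weiss, $S$ is hyperfinite if it satisfies *Reiter's condition*: there are measurable families of probability measures $\lambda_n^x$ on $[x]_S$ with $\|\lambda_n^x-\lambda_n^y\|_1\to0$ for a.e. $(x,y)\in S$. See [CFW, KM].

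Call a Borel map $\phi:X\to[0,1]$ *diffuse* if its law has no atoms. Put
$$R_\phi=\{(x,y)\in R:\phi(x)=\phi(y)\}.$$

The first two lemmas concern arbitrary nonsingular actions. For free actions the first is known [CI, HIK]. We include a proof, which follows an idea of Jones–Schmidt [JS].

**Lemma 2.1.** *Suppose $\mu$ is atomless and $R_\phi$ is hyperfinite for every diffuse $\phi$. Then the action is solid.*

*Proof.* The hypothesis also applies to diffuse maps defined on a subset of $X$: extend them by a Borel injection on the complement.

Let $S\subset R$. Let $E_1,E_2,\dots$ be the atoms of the algebra of $S$-invariant sets, and let $E_0$ be the complement of their union. There is a diffuse $S$-invariant function on $E_0$, so $S|_{E_0}$ is hyperfinite. It remains to show that if $E$ is an atom and $S|_E$ is not strongly ergodic, then $S|_E$ is hyperfinite.

Choose a countable group $\Theta$ of transformations generating $S|_E$. Choose $C_n\subset E$ with $\mu(C_n)/\mu(E)\to\alpha\in(0,1)$ and $\mu(\theta C_n\triangle C_n)\to0$ for all $\theta\in\Theta$. By ergodicity, $1_{C_n}\to\alpha1_E$ weakly. Fix $\beta$ with $\max(\alpha,1-\alpha)<\beta<1$. After passing to a subsequence, we may assume:

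* $\sum_n\mu(\theta C_n\triangle C_n)<\infty$ for each $\theta$;
* $C_n$ splits each non-null atom of the algebra generated by $C_1,\dots,C_{n-1}$ into two parts of relative measure at most $\beta$.

By the second property, $\phi_m=\sum_{n\ge m}3^{-n}1_{C_n}$ is diffuse on $E$. By the first and Borel–Cantelli, $S|_E$ is the increasing union of the hyperfinite relations $S|_E\cap R_{\phi_m}$. ∎

**Lemma 2.2.** *Let $S\subset R$ and $D_g=\{x:(x,gx)\in S\}$. Let $\pi_n$ be tempered representations on separable Hilbert spaces $\mathcal K_n$, and let $\xi_n:X\to\mathcal K_n$ be measurable. Suppose that $\mu\{\|\xi_n\|\ge c\}\to1$ for some $c>0$, and that for every $g$,*
$$\|\xi_n(gx)-\pi_n(g)\xi_n(x)\|\to0\quad\text{in measure on }D_g. \tag{2}$$
*Then $S$ is hyperfinite.*

*Proof.* By nonsingularity, convergence in measure is preserved under composition with a fixed $g$. We may therefore normalize and approximate, so that each $\xi_n$ takes finitely many values, all unit vectors.

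By temperedness, the joint matrix coefficients of finitely many vectors can be approximated, on any finite subset of $G$, by those of vectors in $\ell^2(G;\ell^2)$. So we may assume that $\pi_n$ is left translation on this space.

Put $p_n^x(h)=\|\xi_n(x)(h)\|^2$. Along a subsequence, $\|p_n^{gx}-g_*p_n^x\|_1\to0$ for all $g$ and a.e. $x\in D_g$.

Enumerate $G=\{g_1,g_2,\dots\}$. For $z\in Gx$ let $r_x(z)=g_kz$, where $k$ is least with $g_kz\in[x]_S$. The map $r_x$ depends only on $[x]_S$. Let $\lambda_n^x$ be the image of $p_n^x$ under $h\mapsto r_x(h^{-1}x)$. Since $(gh)^{-1}gx=h^{-1}x$, these measures satisfy Reiter's condition. ∎

The next lemma says that any amount of noise almost surely changes the value of a diffuse function.

**Lemma 2.3.** *Let $(y_i,y_i')_{i\in I}$ be independent pairs of $A$-valued random variables, where $y_i$ and $y_i'$ both have law $\mu_i$. Assume that:*

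* *the law of $(y_i,y'_i)$ is absolutely continuous with respect to $\mu_i\otimes\mu_i$;*
* *for some $\rho<1$ independent of $i$, we have $|\mathbb E f(y_i)f'(y_i')|\le\rho\|f\|_2\|f'\|_2$ for all mean-zero $f,f'\in L^2(\mu_i)$.*

*If $\phi$ is diffuse, then $\mathbb P(\phi(y)=\phi(y'))=0$. Consequently, for each $\varepsilon>0$, some $f=e^{\mathrm ik\phi}$ with $k\in\mathbb N$ satisfies $\operatorname{Re}\mathbb E f(y)\overline{f(y')}<\varepsilon$.*

*Proof.* Each one-coordinate conditional expectation operator fixes the constants and preserves their orthogonal complement, where it has norm at most $\rho$. The same holds for any tensor product of these operators. So the correlation bound holds for functions of any set of coordinates.

Suppose that $\mathbb P(\phi(y)=\phi(y'))>0$. For finite $F\subset I$ and $a\in A^F$, let $\phi_a$ be $\phi$ with its $F$-coordinates frozen at $a$. By martingale convergence, there are $F$ and a set $Z\subset A^F\times A^F$ with $\mathbb P((y_F,y'_F)\in Z)>0$ such that
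$$\mathbb P\big(\phi_a(y)\ne\phi_b(y')\big)<(1-\rho)/9\qquad\text{for }(a,b)\in Z. \tag{3}$$

Fix $(a,b)\in Z$. We claim that the law of $\phi_a$ has an atom of mass greater than $2/3$. Otherwise some point or half-line $C$ satisfies $\mathbb P(\phi_a(y)\in C)\in[1/3,2/3]$. Let $s,s'$ be the standard deviations of $1_C(\phi_a(y))$ and $1_C(\phi_b(y'))$. The mean square difference of these indicators is at least
$$s^2+s'^2-2\rho ss'\ge(1-\rho)s^2\ge 2(1-\rho)/9,$$
contrary to (3). This proves the claim, and it applies equally to $\phi_b$.

Denote the two atoms by $v(a)$ and $v(b)$. They are medians, so they depend measurably on $a$ and $b$. By (3), $v(a)=v(b)$.

By absolute continuity, $Z$ has positive $\mu_F\otimes\mu_F$-measure, where $\mu_F=\bigotimes_{i\in F}\mu_i$. By Fubini, $v$ is defined and constant on a set of positive $\mu_F$-measure. Thus the law of $\phi$ has an atom, a contradiction.

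Finally, the Cesàro means in $k$ of $\mathbb E e^{\mathrm ik(\phi(y)-\phi(y'))}$ converge to $\mathbb P(\phi(y)=\phi(y'))=0$. ∎

For a closed densely defined operator $T$ between Hilbert spaces, let $V(T)=T(1+T^*T)^{-1/2}$. This is a contraction. The following estimate is standard; compare [BJ].

**Lemma 2.4.** *If $B$ is bounded, then $\|V(T+B)-V(T)\|\le\|B\|$.*

*Proof.* The operator $V(T)$ is a corner of $D(1+D^2)^{-1/2}$, where $D=\begin{pmatrix}0&T^*\\T&0\end{pmatrix}$ is self-adjoint. With $r=\sqrt{1+s^2}$, we have the strongly convergent integral
$$D(1+D^2)^{-1/2}=\frac1\pi\int_0^\infty\big[(D+\mathrm ir)^{-1}+(D-\mathrm ir)^{-1}\big]\,ds .$$
Replacing $T$ by $T+B$ changes each resolvent by at most $\|B\|/(1+s^2)$ in norm. Integrate this bound. ∎

Let $\nu=\bigotimes_i\nu_i$ be a product probability measure on $A^I$. On $L^2(\nu)$ let $Q_i=1-E_i$, where $E_i$ integrates out coordinate $i$. Every $f\in L^2(\nu)$ has an orthogonal decomposition $f=\sum_Jf_J$ over finite $J\subset I$, with $Q_if_J=1_J(i)f_J$. Define the *influence vector* $\iota(\nu,f)\in\ell^2(I)$ by
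$$\iota(\nu,f)(i)=\Big(\sum_{J\ni i}\frac{\|f_J\|^2}{1+|J|}\Big)^{1/2}.$$
Directly from the definition,
$$\|\iota(\nu,f)\|^2\ge\tfrac12\operatorname{Var}_\nu(f),\qquad \iota(g_*\nu,f\circ g^{-1})=g\cdot\iota(\nu,f). \tag{4}$$

**Lemma 2.5.** *Let $\nu,\nu'$ be product measures with $\nu_i\sim\nu_i'$ for all $i$. Put $\mathsf D(\nu,\nu')^2=\sum_i\mathsf H(\nu_i,\nu_i')^2$. For Borel functions $f,f'$ bounded by $1$,*
$$\|\iota(\nu,f)-\iota(\nu',f')\|\le\|f-f'\|_{L^2(\nu)}+2\,\mathsf D(\nu,\nu').$$

*Proof.* We may assume $\mathsf D=\mathsf D(\nu,\nu')<\infty$, so that $\nu\sim\nu'$. Put $u_i=(d\nu_i'/d\nu_i)^{1/2}$ and $u=(d\nu'/d\nu)^{1/2}=\prod_i u_i$. Then
$$\|u-1\|_{L^2(\nu)}^2=2-2\prod_i\big(1-\tfrac12\mathsf H(\nu_i,\nu_i')^2\big)\le\mathsf D^2 .$$

Let $Tf=(Q_if)_i\in\bigoplus_iL^2(\nu)$, on its maximal domain. This operator is closed and densely defined, and $T^*Tf_J=|J|f_J$. Hence
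$$\iota(\nu,f)(i)=\|(V(T)f)_i\|.$$

Transport the corresponding operators for $\nu'$ to $L^2(\nu)$ by the unitary of multiplication by $u$. Call the results $Q_i'$ and $T'$. Then $\iota(\nu',f')(i)=\|(V(T')uf')_i\|$.

Both $1-Q_i$ and $1-Q_i'$ act only on the $i$-th tensor factor. There they are the rank-one projections onto $1$ and $u_i$. Therefore
$$\|Q_i-Q_i'\|^2=1-\langle1,u_i\rangle^2\le\mathsf H(\nu_i,\nu_i')^2 .$$
So $T'=T+B$ with $\|B\|\le\mathsf D$. By Lemma 2.4,
$$\|\iota(\nu,f)-\iota(\nu',f')\|\le\|V(T)f-V(T')uf'\|\le\|f-f'\|+\|1-u\|+\mathsf D. \qquad∎$$

## 3. Proof of Theorem A

Fix a diffuse $\phi$ and put $D_g=\{x:\phi(gx)=\phi(x)\}$. By Lemmas 2.1 and 2.2, it suffices to construct maps $\xi_n$ as in Lemma 2.2 for $S=R_\phi$.

### Bernoulli actions

**Step 1: the noise.** Choose increasingly fine finite Borel partitions $\mathcal P_n$ of $A$ that generate its Borel sets. Write $\mathcal P_n(a)$ for the cell containing $a$. Define
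$$\kappa_{n,i}(a)=\Big(1-\frac1n\Big)\mu_i\big(\,\cdot\mid\mathcal P_n(a)\big)+\frac1n\,\mu_i,\qquad \kappa_n(x)=\bigotimes_i\kappa_{n,i}(x_i).$$
On null cells, take the conditional measure to be $\mu_i$. Note that $\kappa_{n,i}(a)\sim\mu_i$ for every $a$.

The associated Markov operator on $L^2(\mu_i)$ is
$$M_{n,i}=\Big(1-\frac1n\Big)\mathbb E[\,\cdot\mid\mathcal P_n]+\frac1n\mathbb E.$$
It is self-adjoint, has norm at most $1-\frac1n$ on mean-zero functions, and tends strongly to $1$. So the operators $M_nf(x)=\int f\,d\kappa_n(x)$, which are the tensor products of the $M_{n,i}$, tend strongly to $1$ on $L^2(\mu)$. In particular,
$$\int_{D_g}\kappa_n(x)(X\setminus D_g)\,d\mu(x)\to0. \tag{5}$$

**Step 2: the noise is almost equivariant.** We claim that for every $g$,
$$\int\mathsf D\big(\kappa_n(x),\,g^{-1}_*\kappa_n(gx)\big)^2\,d\mu(x)\to0. \tag{6}$$
Since $g^{-1}_*\kappa_n(gx)=\bigotimes_i\kappa_{n,gi}(x_i)$, the integral is a sum over $i$. By joint convexity of $\mathsf H^2$, its $i$-th term is at most $\frac1n\mathsf H(\mu_i,\mu_{gi})^2+e_{n,i}$, where
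$$e_{n,i}=\sum_{P\in\mathcal P_n}\mu_i(P)\,\mathsf H\big(\mu_i(\cdot|P),\mu_{gi}(\cdot|P)\big)^2 .$$
Let $u=(d\mu_{gi}/d\mu_i)^{1/2}>0$, and take norms in $L^2(\mu_i)$. Summing over non-null cells,
$$e_{n,i}=\sum_P\|1_P\|^2\,\Big\|\frac{1_P}{\|1_P\|}-\frac{u1_P}{\|u1_P\|}\Big\|^2\le4\sum_P\|(1-u)1_P\|^2=4\,\mathsf H(\mu_i,\mu_{gi})^2 .$$
For fixed $i$, martingale convergence gives
$$e_{n,i}=2\int\Big(1-\frac{\mathbb E[u\mid\mathcal P_n]}{\mathbb E[u^2\mid\mathcal P_n]^{1/2}}\Big)d\mu_i\to0 .$$
Now (6) follows from (1) and dominated convergence.

**Step 3: the Reiter sequence.** Fix $n$. Sample $x$ from $\mu$, and then sample $y,y'$ independently from $\kappa_n(x)$. The pairs $(y_i,y_i')$ satisfy the hypotheses of Lemma 2.3 with $\rho=(1-\frac1n)^2$. Also $\mathbb Ef(y)\overline{f(y')}=\|M_nf\|_2^2$. So there is $f_n=e^{\mathrm ik_n\phi}$ with $\|M_nf_n\|_2^2<1/n$. Put
$$\xi_n(x)=\iota(\kappa_n(x),f_n)\in\ell^2(I).$$
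This map is measurable, because each $\|(f_n)_J\|^2$ is a finite combination of iterated integrals against measurable kernels. By (4),
$$\|\xi_n(x)\|^2\ge\tfrac12\big(1-|M_nf_n(x)|^2\big),$$
so $\mu\{\|\xi_n\|\ge\frac12\}\to1$.

Again by (4), $g^{-1}\cdot\xi_n(gx)=\iota(g^{-1}_*\kappa_n(gx),f_n\circ g)$. Moreover $f_n\circ g=f_n$ on $D_g$, however large $k_n$ is. Lemma 2.5 therefore gives
$$\|\xi_n(gx)-g\cdot\xi_n(x)\|\le2\,\kappa_n(x)(X\setminus D_g)^{1/2}+2\,\mathsf D\big(\kappa_n(x),g^{-1}_*\kappa_n(gx)\big).$$
By (5) and (6), condition (2) holds. The representation $\ell^2(I)$ is tempered because the stabilizers are amenable. This proves Theorem A(1). ∎

### Gaussian actions

Let $v\mapsto\pi_gv+c_g$ be the affine action on $\mathcal H=\ell^2_{\mathbb R}(\mathbb N)$, and fix $m\geq 1$ such that $\pi^{\otimes m}$ is tempered. Let $(X,\mu)=(\mathbb R,N(0,1))^{\mathbb N}$, and extend each $\pi_g$ to a measurable linear map of $X$. For $r>0$ put $g\cdot_rz=\pi_gz+rc_g$. The action in the theorem is $gx=g\cdot_1x$.

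The Koopman representation of $\cdot_r$ is
$$(U^r_gF)(z)=F(g^{-1}\cdot_rz)\exp\big(\tfrac r2\langle c_g,z\rangle-\tfrac{r^2}4\|c_g\|^2\big),$$
and $\|U_g^r1-1\|\le r\|c_g\|/2$.

Let $\nabla:L^2(\mu)\to L^2(\mu)\otimes\mathcal H$ be the closed Gaussian gradient. The span of the exponentials of linear functionals is a $U^r$-invariant core. On it, the product rule gives
$$\nabla U^r_gF=(U^r_g\otimes\pi_g)\nabla F+\tfrac r2\,U^r_gF\otimes c_g .$$
Put $V=V(\nabla)$ and $V_m=(V\otimes1^{\otimes(m-1)})\cdots(V\otimes1)V$. By Lemma 2.4,
$$\|V_mU^r_g-(U^r_g\otimes\pi_g^{\otimes m})V_m\|\le mr\|c_g\|/2. \tag{7}$$
Write $F=\sum_dF^{(d)}$ for the Wiener chaos decomposition. The gradient lowers the degree by one, and $\nabla^*\nabla F^{(d)}=dF^{(d)}$. Hence
$$\|V_mF\|^2=\sum_{d\ge m}\frac{d-m+1}{d+1}\|F^{(d)}\|^2\ge\frac1{m+1}\sum_{d\ge m}\|F^{(d)}\|^2. \tag{8}$$

Take $\theta=1/n$ and $r=\tan(\theta/2)$. Let $x,z$ be independent with law $\mu$, and put $y=x\cos\theta+z\sin\theta$. For $f=e^{\mathrm ik\phi}$ set $F_x(z)=f(y)$.

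Let $z'$ be standard Gaussian with coordinatewise correlation $1/2$ with $z$, the pair $(z,z')$ being independent of $x$. Put $y'=x\cos\theta+z'\sin\theta$. By Mehler's formula,
$$\mathbb Ef(y)\overline{f(y')}=\int\sum_d2^{-d}\|F_x^{(d)}\|^2\,d\mu(x).$$
The Gaussian pairs $(y_i,y_i')$ satisfy the hypotheses of Lemma 2.3 with $\rho=1-\frac12\sin^2\theta$. Choose $k$ so that this integral is less than $1/n$, and put $\xi_n(x)=V_mF_x$. Since $\|F_x\|=1$, (8) gives $\mu\{\|\xi_n\|^2\ge\frac1{2(m+1)}\}\to1$.

Since $\cos\theta+r\sin\theta=1$, we have $(gx)\cos\theta+(g\cdot_rz)\sin\theta=gy$. Thus
$$(U^r_{g^{-1}}F_{gx})(z)=f(gy)\,(U^r_{g^{-1}}1)(z),$$
and so
$$\|F_{gx}-U_g^rF_x\|\le r\|c_g\|/2+2\,\mathbb P(y\notin D_g\mid x)^{1/2}.$$
The right side tends to zero in measure on $D_g$, by strong continuity of the Ornstein–Uhlenbeck semigroup. Together with (7), this proves (2) for the representations $U^r\otimes\pi^{\otimes m}$. These are tempered by Fell's absorption principle. This proves Theorem A(2). ∎

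*Proof of Corollary B.* Put $N=L^\infty(X)\rtimes G$. For bi-exact $G$, the algebra $N$ is solid provided that $B'\cap N$ is amenable for every diffuse $B\subset L^\infty(X)$. This follows from [HV, Theorem C], as noted in [VV, Introduction]; see also the proof of [HIK, Theorem 4.7]. Such a $B$ is generated by one diffuse function $\phi$. By freeness, $B'\cap N$ is the von Neumann algebra of $R_\phi$, and we have shown that $R_\phi$ is hyperfinite. ∎

## 4. Proof of Theorem C

For any nonsingular action we have
$$\int f(gx)w_x(g)\,d\mu(x)=\int f\,d\mu,\qquad w_x(hg)=w_{gx}(h)\,w_x(g)\quad\text{a.e.}$$

**Lemma 4.1.** *For every conservative nonsingular action there are measurable families of probability measures $K_n(x,\cdot)$ on $G$ such that:*

1. *$\int\sum_gK_n(x,g)f(gx)\,d\mu(x)\le2\int f\,d\mu$ for all $f\ge0$;*
2. *$K_n(x,g)\to0$ for every $g$ and a.e. $x$;*
3. *if $C^{-1}w_x\le w_{x'}\le Cw_x$ on $G$, then $K_n(x,g)\le C^6K_n(x',g)$ for all $n$ and $g$.*

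*Proof.* Let $B_n$ be nonempty finite symmetric sets increasing to $G$. With $B=B_n$ and $w=w_x$, define
$$W(g)=\sum_{s\in B}w(sg),\qquad q(g)=\frac{w(g)}{W(g)},\qquad L(h)=1+\sum_{s\in B}q(sh),$$
$$K_n(x,g)=\sum_{h\in B}\frac{w(h)}{W(e)}\cdot\frac{1_{\{h\}}(g)+1_{Bh}(g)\,q(g)}{L(h)} .$$
This is a probability measure in $g$. When $w$ changes by a factor at most $C$, each of $w(h)/W(e)$, $q(g)$ and $L(h)$ changes by a factor at most $C^2$. This proves (3) of the lemma.

Put $q_n(x)=1/\sum_{s\in B}w_x(s)$. By the cocycle identity, $q(g)=q_n(gx)$. By conservativity, $q_n\to0$ a.e. Since $L\ge1$,
$$K_n(x,g)\le q_n(x)w_x(g)+q_n(gx)\to0,$$
which proves the second property.

For the first property, define positive operators
$$Pf(x)=q_n(x)\sum_{h\in B}w_x(h)f(hx),\qquad P'f(x)=\sum_{s\in B}q_n(sx)f(sx).$$
Then $P1=1$. Since $B$ is symmetric, a change of variables gives $\int f_1\,Pf_2\,d\mu=\int f_2\,P'f_1\,d\mu$ for $f_1,f_2\ge0$. The operator with kernel $K_n$ is
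$$f\mapsto P\Big(\frac{f+P'f}{1+P'1}\Big).$$
The integral to be bounded therefore equals
$$\int\frac{P'1}{1+P'1}\,(f+P'f)\,d\mu\le\int(f+P'f)\,d\mu=2\int f\,d\mu. \qquad∎$$

Now consider a Bernoulli action as in Theorem C. For each orbit in $I$, choose one marginal as a reference measure. Let $\rho_i:A\to(0,\infty)$ be a Borel density of $\mu_i$ with respect to it. Put
$$b_i(a)=\sup_{j,j'\in Gi}|\log\rho_j(a)-\log\rho_{j'}(a)| .$$
Then $b_{gi}=b_i$, and $b_i<\infty$ a.e. by (D). We use the version
$$w_x(g)=\prod_i\frac{\rho_{gi}(x_i)}{\rho_i(x_i)},$$
which converges a.e. along a fixed enumeration of $I$. Suppose that $x,x'$ agree outside a finite set $E$, and that $b_i(x_i),b_i(x_i')\le M$ for $i\in E$. Then
$$e^{-2M|E|}\,w_x\le w_{x'}\le e^{2M|E|}\,w_x. \tag{9}$$
So $\{x:\sum_gw_x(g)=\infty\}$ is a tail event modulo null sets. By Kolmogorov's law, the action is dissipative or conservative.

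Assume that it is conservative, and fix $U_1,\dots,U_k$ of positive measure. To prove (W) we modify a point in two distant finite sets of coordinates. The first modification controls the point, and the second controls its image under $g$.

**Step 1: choice of a window.** For finite $F\subset I$ and $a\in A^F$, let $x[a]$ be $x$ with its $F$-coordinates replaced by $a$. By reverse martingale convergence and tail triviality,
$$\mu_F\{a:x[a]\in U_j\}\to\mu(U_j)\quad\text{a.e. as }F\uparrow I.$$
So we can fix $F$, $M$ and $\eta>0$ with the following property. If $A_M=\{a\in A^F:b_i(a_i)\le M\text{ for all }i\in F\}$, then
$$X'=\big\{x: x_F\in A_M,\ \ \mu_F\{a\in A_M:x[a]\in U_j\}\ge\eta\ \text{ for all }j\big\}$$
has measure greater than $0.9$.

**Step 2: sampling.** Sample $x$ from $\mu$, and then $g$ from $K_n(x,\cdot)$. Independently, sample $a_1,\dots,a_k,a_1',\dots,a_k'$ from $\mu_F$.

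By Lemma 4.1(1), the law of $gx$ is at most $2\mu$. By Lemma 4.1(2) and finiteness of the stabilizers,
$$\mathbb P\big((gF\cup g^{-1}F)\cap F'\ne\emptyset\big)\to0\quad\text{for every finite }F'\subset I. \tag{10}$$
Let $\mathcal E_n$ be the event that

* $x,gx\in X'$ and $F\cap g^{-1}F=\emptyset$;
* for every $j$, we have $a_j,a_j'\in A_M$, $x[a_j]\in U_j$ and $(gx)[a_j']\in U_j$.

Then $\liminf_n\mathbb P(\mathcal E_n)\ge0.7\,\eta^{2k}$. On $\mathcal E_n$ define
$$x_{jl}=g^{-1}\Big(\big(g(x[a_j])\big)[a_l']\Big).$$
This is $x$ with $a_j$ written on $F$ and a translate of $a_l'$ written on $g^{-1}F$.

**Step 3: the modified points have controlled laws.** By (9) and Lemma 4.1(3), on $\mathcal E_n$ we have
$$K_n(x,g)\le e^{24M|F|}K_n(x_{jl},g).$$
Fix $g$ with $F\cap g^{-1}F=\emptyset$. Under $\mu\otimes\mu_F\otimes\mu_F$, the law of $x_{jl}$ has density $z\mapsto\prod_{i\in g^{-1}F}\rho_{gi}(z_i)/\rho_i(z_i)$ with respect to $\mu$. This density is at most $e^{M|F|}$ at points arising from $a_l'\in A_M$. Hence, with $C=e^{25M|F|}$,
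$$\mathbb E\big[1_{\mathcal E_n}\Phi(x_{jl},g)\big]\le C\int\sum_gK_n(z,g)\Phi(z,g)\,d\mu(z)\qquad\text{for all }\Phi\ge0.$$
Thus, restricted to $\mathcal E_n$, the laws of $x_{jl}$ and $gx_{jl}$ are at most $C\mu$ and $2C\mu$. The constant $C$ does not depend on $n$.

**Step 4: conclusion.** The point $x[a_j]$ has law $\mu$ and differs from $x_{jl}$ only on $g^{-1}F$. Let $U$ be any set depending on finitely many coordinates. By (10) and Step 3,
$$\limsup_n\mathbb P(\mathcal E_n,\ x_{jl}\notin U_j)\le(1+C)\,\mu(U\triangle U_j).$$
The right side can be made arbitrarily small, so the left side is zero.

Similarly, $(gx)[a_l']$ has law at most $2\mu$ and differs from $gx_{jl}$ only on $gF$. Hence $\mathbb P(\mathcal E_n,\ gx_{jl}\notin U_l)\to0$.

So for large $n$, with positive probability, $\mathcal E_n$ holds and $x_{jl}\in U_j\cap g^{-1}U_l$ for all $j,l$. Since $G$ is countable, this happens with positive probability for one fixed $g$. By Step 3, all the sets $U_j\cap g^{-1}U_l$ then have positive measure. This proves (W).

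Property (W) clearly implies ergodicity. More generally, let $f$ be an equivariant measurable map from $X$ to a separable metric space on which $G$ acts isometrically. Suppose its essential range contains two points at distance $d>0$. Let $U_1,U_2$ be the preimages of the balls of radius $d/5$ around them. No translate of $U_1$ can meet both $U_1$ and $U_2$ in positive measure, contrary to (W). So $f$ is constant.

Finally, let $G\curvearrowright Y$ be an ergodic probability measure preserving action. An invariant subset of $X\times Y$ defines an equivariant map $X\to L^2(Y)$, which must be constant. So $X\times Y$ is ergodic. This is weak mixing. ∎

## 5. Proof of Theorem D

An essentially free conservative action is atomless. By Theorems A and C, a nondissipative action as in Theorem D is therefore solid and ergodic. So its orbit relation is hyperfinite or strongly ergodic. A free action with hyperfinite orbit relation is amenable [Zi]. It remains to prove the following proposition. Its first two steps follow the classical boundary argument of Adams [Ad].

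**Proposition 5.1.** *If $G$ has a nonelementary action on a hyperbolic graph $\Gamma$, then no amenable nonsingular action of $G$ satisfies (W).*

*Proof.* Suppose that $G\curvearrowright X$ is amenable and satisfies (W). In particular it is ergodic.

**Step 1.** *There is no equivariant measurable family $(\sigma_x)$ of probability measures on the nonempty bounded subsets of $\Gamma$.*

Given such a family, let $Z_r(x)$ be the set of vertices $v$ such that the subsets of the ball $B(v,r)$ have $\sigma_x$-measure greater than $1/2$. This set is equivariant and has diameter at most $2r$. By ergodicity, for some $r$ it is nonempty a.e.

Choose $v$ such that $U_1=\{x:v\in Z_r(x)\}$ has positive measure. Choose $g_0$ with $d(v,g_0v)>4r$, and put $U_2=g_0U_1$. By (W), some $gU_1$ meets both $U_1$ and $U_2$ in positive measure. Then $gv$ is within $2r$ of both $v$ and $g_0v$, which is impossible.

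**Step 2.** *There is an equivariant measurable map $x\mapsto\Lambda(x)$ to subsets of $\partial\Gamma$ with one or two points.*

Let $Y$ be the horofunction compactification of $\Gamma$. It is a compact metrizable $G$-space. We use two facts from [MT, §3]:

* the near-minimizers of a horofunction that is bounded below form a nonempty bounded set, equivariantly;
* the horofunctions that are unbounded below map continuously and equivariantly to $\partial\Gamma$.

Amenability gives an equivariant measurable map $X\to\operatorname{Prob}(Y)$ [Zi]. By Step 1 and ergodicity, almost all of these measures are carried by horofunctions unbounded below. We obtain equivariant measures $m_x$ on $\partial\Gamma$.

Three distinct boundary points equivariantly determine a nonempty bounded set of approximate centres. By Step 1 again, $m_x^{\otimes3}$ gives measure zero to distinct triples. So $\Lambda(x)=\operatorname{supp}m_x$ has at most two points.

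**Step 3.** Let $\varrho$ be a visual metric on $\partial\Gamma$, of diameter at most $1$. Isometries of $\Gamma$ preserve cross-ratios up to a uniform constant. That is, there is $C$ such that for all $g\in G$ and $p,q,r,s\in\partial\Gamma$,
$$\varrho(gp,gq)\,\varrho(gr,gs)\,\varrho(p,r)\,\varrho(q,s)\le C\,\varrho(p,q)\,\varrho(r,s)\,\varrho(gp,gr)\,\varrho(gq,gs). \tag{11}$$

The essential range of $\Lambda$, for the Hausdorff metric, is nonempty and $G$-invariant. Choose $\Lambda_1$ in it. All orbits in $\partial\Gamma$ are infinite, so by Neumann's lemma some translate $\Lambda_2$ of $\Lambda_1$ is disjoint from $\Lambda_1$. Let $\Delta>0$ be the least distance between a point of $\Lambda_1$ and a point of $\Lambda_2$. Fix $\zeta_j\in\Lambda_j$.

For $0<\varepsilon<\Delta/2$, let $U_j$ be the set of $x$ such that $\Lambda(x)$ is within Hausdorff distance $\varepsilon$ of $\Lambda_j$. By (W), there are $g$ and points $x_{jl}\in U_j\cap g^{-1}U_l$, for $j,l\in\{1,2\}$, at which equivariance holds. Choose $p_{jl}\in\Lambda(x_{jl})$ within $\varepsilon$ of $\zeta_j$. Then $gp_{jl}$ is within $\varepsilon$ of $\Lambda_l$.

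Apply (11) to $(p,q,r,s)=(p_{11},p_{12},p_{21},p_{22})$. It gives
$$(\Delta-2\varepsilon)^4\le4C\varepsilon^2,$$
which is false for small $\varepsilon$. ∎

## 6. A conservative Bernoulli action that is not ergodic

**Proposition 6.1.** *The free group $G=\langle t_1,t_2,\dots\rangle$ has an essentially free nonsingular Bernoulli action, with $I=G$ and a four-point base, that is conservative and not ergodic.*

*Proof.* Put $G_0=\{e\}$ and $G_n=\langle t_1,\dots,t_n\rangle$. Choose finite sets $E_n\subset G_{n-1}$ such that every finite subset of $G$ occurs in the sequence.

Each element of $G_n\setminus G_{n-1}$ is uniquely of the form $uh$, where $h\in G_{n-1}$ and $u\in G_n$ is a reduced word ending in $t_n^{\pm1}$. Define $\omega:G\to\mathbb Z/2$ inductively by
$$\omega(e)=0,\qquad \omega(uh)=\omega(h)+1_{E_n}(h).$$

The function $\omega+1_{E_n}$ is invariant under left multiplication by $t_n$. Indeed, on $G_n$ it depends only on the longest suffix lying in $G_{n-1}$, and multiplication by $t_n$ does not change this suffix. For $m>n$, multiplication by $t_n$ preserves $G_m\setminus G_{m-1}$ and the longest suffix lying in $G_{m-1}$.

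It follows that
$$t_n(\omega+1_E)=\omega+1_{E_n}+1_{t_nE_n}+1_{t_nE}.$$
So the countable set $\Omega=\{\omega+1_E:E\subset G\text{ finite}\}$ is $G$-invariant, and the parity of $|E|$ is $G$-invariant. Every point of $\Omega$ is fixed by some $t_n$, so it has infinite stabilizer.

Choose $\varepsilon_g\in(0,1)$ with $\sum_g\varepsilon_g<\infty$. Put
$$\nu_g=(1-\varepsilon_g)\delta_{\omega(g)}+\varepsilon_g\delta_{\omega(g)+1}.$$
The measure $\nu=\bigotimes_g\nu_g$ is carried by $\Omega$ and charges each of its points. It is therefore quasi-invariant.

Let $\mu_g$ be the product of $\nu_g$ with the uniform measure on $\{0,1\}$. The resulting Bernoulli action is the product of $(\Omega,\nu)$ with a measure preserving Bernoulli action. It is nonsingular and essentially free. We have $w_x(g)=1$ whenever $g$ fixes the $\Omega$-coordinate of $x$, so it is conservative. The parity of $|E|$ is a nonconstant invariant function. ∎
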